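# Projective embeddings of $\overline M_g$

Claude

*Autonomous unpublished manuscript*

## Introduction.

We work over $\mathbb C$, with $g\ge3$. Let $\overline{\mathcal M}_g$ be the moduli stack of stable curves and $\overline M_g$ its coarse space. A divisor class on the stack *descends* if it comes from a line bundle on $\overline M_g$, that is, if all automorphism groups act trivially on its fibres.

Faber [Fa] asked which divisors are ample and which are very ample. His proposed answer to the first question has been disproved by Alexeev [Al]. For the second he found necessary divisibility conditions in genus 2 and 3, which give the lower bounds 516 and 650924662500 for the degree of a projective embedding. This paper treats the second question in large genus. General theorems such as [Ko] give very ampleness only for a further multiple of a line bundle on $\overline M_g$. We show that no multiple is needed for the divisors $a\lambda-b\delta$.

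In §1 we bound the number of isomorphic fibres in a one-dimensional family. This gives a lower bound, inverse polynomial in $g$, for the Seshadri constant of $\kappa=12\lambda-\delta$ at every point of the stack. All later results depend on it.

In §2 we deduce a sufficient condition for very ampleness, and in §3 a necessary one. For $g\ge51$ they meet on the plane of Cornalba and Harris [C-H]: *the divisor $a\lambda-b\delta$ is very ample if and only if it descends and $a>11b>0$.* We also show that the least degree of any projective embedding of $\overline M_g$ is $\exp((6+o(1))g^2)$.

In §4 we prove that, for large $g$, all embeddings by divisors $a\lambda-b\delta$ are projectively normal and cut out by quadrics. In genus 0 this was proved for $\kappa$ by Keel and Tevelev [K-T]. We also find the top degree of a generator of the log canonical ring of the stack: it is $\exp((1+o(1))\sqrt{2g\log g})$.

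We do not determine the ample cone. Very ampleness also remains undecided in an exponentially thin layer along its boundary, and the criterion above remains open for $g\le50$.

## 1. Isomorphic fibres in one-dimensional families.

Let $f:S\to B$ be a non-isotrivial family of stable curves over a smooth complete curve, and let $X$ be a stable curve. For $b\in B$ with local parameter $t$, let $m_b$ be the largest $m$ such that the family is isomorphic modulo $t^m$ to the constant family with fibre $X$. Put $m_X(S)=\sum_b m_b$. This is the degree of the pull-back of the reduced closed substack of $\overline{\mathcal M}_g$ supported at $[X]$.

In this section a divisor class also denotes its degree on $B$. Our inequalities are homogeneous under finite base change, so we make such base changes freely.

We use the following facts ([C-H], [Fu], [ACG]). The classes $\lambda$ and $\kappa-\lambda$ are nef, and $\kappa$ is ample. The sheaf $\omega=\omega_{S/B}$ is nef, with $\omega^2=\kappa$. The Hodge bundle $E=f_*\omega$ is nef, so its subbundles have degree at most $\lambda$.

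The idea of studying a family through the branch points of a pencil at a Weierstrass point goes back to Arbarello and Diaz; see [Di]. We make it quantitative.

**Lemma 1.** *Suppose that the general fibre of $S$ and the curve $Y$ are smooth, of genus $h\ge2$. Then $m_Y(S)\le78000\,h^{12}\kappa$.*

*Proof.* We first construct a nonconstant function of small degree on $B$. Wronskians are formed with the derivation $\mathcal O_S\to\omega$, so they are regular at the nodes as well.

The Wronskian of $E$ is a nonzero section of $\omega^{h(h+1)/2}\otimes f^*\det E^{-1}$. After base change, the horizontal part of its divisor is $\sum\mu_iw_i$, with sections $w_i$ and $\sum\mu_i=h^3-h$. Intersecting with $\omega$, we find among these a section $w$ with
$$0\le\omega\cdot w\le\kappa/(2h-2).$$

Let $n_1<\dots<n_h$ be the orders of the differentials along $w$ on the general fibre. Clifford's theorem gives $\sum(n_i+1)\le h^2$. Let $F_i\subset E$ be the subbundle of differentials of order at least $n_i$. Leading coefficients give injections $F_i/F_{i+1}\to w^*\omega^{n_i+1}$. Let $J$ be the sum of their zero divisors, and let $P=F_{h-1}$, a bundle of rank 2. Then
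$$\deg J\le h\kappa,\qquad \deg P\ge\lambda-h\kappa.$$

The Wronskian of $P$ is a nonzero section of $\omega^3\otimes f^*\det P^{-1}$. After base change, its horizontal part is $\sum\nu_jr_j$, with sections $r_j$, and
$$\sum\nu_j\,\omega\cdot r_j\le3\kappa-(2h-2)\deg P\le2h^2\kappa.$$
Let $k_j-1$ be the least order along $r_j$ of a differential in $P$. Since $\nu_j\ge\max(1,2k_j-2)$, we have $k_j\le\nu_j$. Leading coefficients give a nonzero map $P\to r_j^*\omega^{k_j}$, with image $Q_j$ and zero divisor $I_j$. Its kernel has degree at most $\lambda$. Therefore
$$-h\kappa\le\deg Q_j\le2h^2\kappa,\qquad \deg I_j\le3h^2\kappa.$$

The quotients $Q_j$ are sections of $\mathbb P(P)$. On a general fibre they include all branch points of the map to $\mathbb P^1$ defined by $P$. There are only finitely many covers of given degree and branch set, and $S$ is not isotrivial. So four of these sections, say $Q_1,\dots,Q_4$, are distinct and have nonconstant cross-ratio
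$$\rho=\frac{[12][34]}{[13][24]}.$$
Here $[ij]$ is the determinant of $P\to Q_i\oplus Q_j$. Its zero divisor has degree at most $5h^2\kappa$, so $\deg\rho\le10h^2\kappa$.

Now take $b$ with $m=m_b>0$, and put
$$m'=\lceil m/h^2\rceil,\qquad m''=\lceil m'/6h\rceil.$$
Fix a trivialization modulo $t^m$. We use a basis of $E$ and fibre coordinates $z$ which lift constant ones, and write $\partial=\partial/\partial z$. Note that a function congruent to a constant modulo $t^k$ is either a unit or divisible by $t^k$.

Near $w(b)$, the Wronskian of $E$ is congruent modulo $t^m$ to a unit times $z^\mu$. Here $\mu\le h^2$ is the weight of the Weierstrass point $w(b)$ of $Y$. Hence $w$ is constant modulo $t^{m'}$.

If $u_j\,dz$ is our basis of $E$, then $\det\big((\partial^{n_i}u_j)(w)\big)$ is a local equation for $J$, because the matrix is triangular in a basis adapted to the $F_i$. So either $J$ has multiplicity at least $m'$ at $b$, or this determinant is a unit.

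Assume the latter. Then $P$ is the kernel of the first $h-2$ rows, so it is constant modulo $t^{m'}$. Its fibre $P_b$ is spanned by the differentials of the two highest orders at $w(b)$. The Wronskian of $P_b$ has $6h-6$ zeros, counted with multiplicity. As before, each $r_j$ is therefore constant modulo $t^{m''}$, and so are the maps $P\to r_j^*\omega^{k_j}$. There are now two possibilities:

a) one of $I_1,\dots,I_4$, $\operatorname{div}[13]$, $\operatorname{div}[24]$ has multiplicity at least $m''$ at $b$;

b) $\rho$ is regular at $b$ and $\rho\equiv\rho(b)$ modulo $t^{m''}$.

In case b), the value $\rho(b)$ is determined by a Weierstrass point of $Y$ and four zeros of the Wronskian of its pencil. There are at most $h^3(6h)^4$ such values. Summing over $b$ gives
$$\sum_b m''\le\big(h+12h^2+10h^2+1296h^7\cdot10h^2\big)\kappa\le13000\,h^9\kappa.$$
Since $m\le6h^3m''$, the lemma follows. ∎

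**Theorem 2.** *For every non-isotrivial family $S\to B$ of stable curves of genus $g$ and every stable curve $X$,*
$$m_X(S)\le10^5g^{12}\kappa.$$

*Proof.* After base change, normalize along the nodes of the generic fibre. We obtain families of stable pointed curves with smooth general fibre. Choose a non-isotrivial one, $S'$, of genus $h$ with $k\le2g$ marked points. It is constant modulo $t^{m_b}$ at every $b$.

For pointed curves we use the ample class $\kappa=12\lambda-\delta+\sum\psi_i$. It is additive under gluing. If $\pi$ forgets the $i$-th point, then $\kappa=\pi^*\kappa+\psi_i$, and the $\psi_i$ are nef [ACG]. It follows that on $S'$, and on every family obtained from it by forgetting points, each of $\kappa,\lambda,\psi_i$ has degree at most the $\kappa$ of $S$.

If $S'_b$ is singular, then $b$ contributes at least $m_b$ to the degree of $\delta$ on $S'$. These points contribute at most $(2g+11)\kappa$ in all.

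At every other point with $m_b>0$, the fibre $S'_b$ is the normalization of a component of $X$, marked by the points over the nodes. There are fewer than $6g$ such points on all components together. We bound this part of the sum in four cases.

a) $h=0$. Four of the marked points have nonconstant cross-ratio. This function has degree at most $\kappa$. At $b$ it is congruent modulo $t^{m_b}$ to one of at most $(6g)^4$ constants. The sum is at most $(6g)^4\kappa$.

b) $h=1$ and the $j$-invariant is nonconstant. It has degree $12\lambda$, and at most $g$ values occur. The sum is at most $12g\kappa$.

c) $h\ge1$ and the underlying family is isotrivial. After base change it is $Y\times B$, with the first marked point as origin if $h=1$. Some marked point gives a nonconstant map $p:B\to Y$. Its $\psi$-class has degree $(2h-2)\deg p$ on $\overline{\mathcal M}_{h,1}$ if $h\ge2$, and degree $\deg p$ on $\overline{\mathcal M}_{1,2}$ if $h=1$. Thus $\deg p\le\kappa$.

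Stable curves have no infinitesimal automorphisms, so $p$ is constant modulo $t^{m_b}$. The number of possible values is at most $6g\cdot84g$ if $h\ge2$, and at most $6(6g)^2$ if $h=1$. The sum is at most $504g^2\kappa$.

d) $h\ge2$ and the underlying family is not isotrivial. At most $g/h$ curves $Y$ occur. By Lemma 1 the sum is at most $78000\,g^{12}\kappa$.

In each case the total is at most $10^5g^{12}\kappa$. ∎

## 2. Sufficient conditions for very ample divisors on $\overline M_g$.

Put $n=3g-3$ and $c=10^5g^{12}$. For a point $x$ of the stack, let $\mathfrak m_x$ be the ideal of the reduced substack supported at $x$. The canonical class of the stack is
$$K=13\lambda-2\delta=2\kappa-11\lambda.$$

We use Kodaira vanishing for projective orbifolds [Ba]: $H^i(K+A)=0$ if $A$ is ample and $i>0$. The passage from Seshadri constants to jets is Demailly's [De].

**Proposition 3.** *Let $s\ge0$, and suppose that $D-\big((n+s)(2c+1)+2\big)\kappa$ is nef. Then, for all points $x\ne y$,*
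$$H^1\big(\overline{\mathcal M}_g,\mathcal O(D)\otimes\mathfrak m_x^{s+1}\mathfrak m_y^{s+1}\big)=0.$$

*Proof.* Blow up $\mathfrak m_x\mathfrak m_y$, with exceptional divisor $Z$. We omit pull-backs from the notation.

The class $2c\kappa-Z$ is positive on curves in $Z$, and nonnegative on all other curves by Theorem 2. Since $m\kappa-Z$ is ample for large $m$, the class $(2c+1)\kappa-Z$ is ample.

The blow-up has canonical class $K+(n-1)Z$. By hypothesis, $D-K-(n+s)Z$ is the sum of an ample class and a nef class. Thus $H^1(D-(s+1)Z)=0$. This is the required group. ∎

To separate tangent vectors on the coarse space, we must bound the degrees of its local coordinates.

**Lemma 4.** *Let $G=\operatorname{Aut}(X)$ act on the cotangent space $V$ of the stack at $[X]$. The ring $(\operatorname{Sym}V)^G$ is generated in degrees at most $n(84g)^2$.*

*Proof.* Let $X_v$ be the normalized components of $X$, and let $D_v\subset X_v$ be the divisor over the nodes. As a representation, $V$ is the sum of the spaces $H^0(X_v,2K_{X_v}+D_v)$ and of one line for each node. That line is the tensor product of the cotangent lines of the two branches.

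The Hurwitz bound gives
$$\sum_v|\operatorname{Aut}(X_v,D_v)|\le42\sum_v\deg(K_{X_v}+D_v)<84g.$$
So a quadratic differential on one component, or a cotangent vector at one branch, has an orbit of size less than $84g$. Hence $V$ has a basis $\ell_1,\dots,\ell_n$ whose orbits have size at most $q=(84g)^2$.

Let $I$ be the ideal generated by the invariants of degrees $1,\dots,q$. The monic polynomial whose roots are the orbit of $\ell_i$ shows that $\ell_i^q\in I$. Therefore every form of degree greater than $nq$ lies in $I$. By averaging over $G$, an invariant of such a degree is a polynomial in invariants of lower degree. ∎

**Theorem 5.** *If $D$ descends and $D-10^{10}g^{15}\kappa$ is nef, then $D$ is very ample on $\overline M_g$.*

*Proof.* For $s=n(84g)^2$ we have $(n+s)(2c+1)+2<10^{10}g^{15}$. By Proposition 3, the sections of $D$ take arbitrary invariant $s$-jets at any two points.

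Since $D$ descends, it has an invariant local generator at each point. So its sections have no common zero and separate points.

The completed local ring of $\overline M_g$ at $[X]$ is the completion of $(\operatorname{Sym}V)^G$. By Lemma 4, its cotangent space is spanned by invariants of degree at most $s$, and the invariants of higher degree lie in the square of the maximal ideal. So the sections separate tangent vectors. ∎

## 3. Necessary conditions and the degree of a projective embedding.

The classes $\lambda,\delta_0,\dots,\delta_{[g/2]}$ are a basis of the Picard group of the stack [A-C]. Write $D=a\lambda-\sum b_i\delta_i$, with the convention $b_i=b_{g-i}$ for $0<i<g$. Put
$$N_g=\prod_{5\le p\le2g-1}p\qquad(p\text{ prime}).$$

Let $p=2h+1$ be one of these primes, and let $Y_p$ be the curve $y^2=x^p-1$, of genus $h$. Consider the automorphism $x\mapsto\zeta x$ of order $p$, and record its eigenvalues by their exponents modulo $p$.

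On the differentials $x^{j-1}dx/y$, for $1\le j\le h$, the exponents have sum $(p^2-1)/8\equiv-1/8$. On the cotangent line at $(0,\sqrt{-1})$ the exponent is $1$. At infinity, where $x^h/y$ is a parameter, it is $h\equiv-1/2$.

Attach $Y_p$ at one of these two points to a smooth curve of genus $g-h$, and extend the automorphism by the identity. Its exponent on the fibre of $D$ is respectively
$$-a/8+b_h\qquad\text{or}\qquad-a/8-b_h/2.\tag{1}$$
Both vanish modulo $p$ only if $p$ divides $a$ and $b_h$. This proves:

**Proposition 6.** *If $a\lambda-\sum b_i\delta_i$ descends, then $N_g$ divides $a$. If $a\lambda-b\delta$ descends, then $N_g$ divides $a$ and $b$.*

**Theorem 7.** *Assume $g\ge51$. The divisor $a\lambda-b\delta$ is very ample on $\overline M_g$ if and only if it descends and $a>11b>0$.*

*Proof.* By [C-H], this divisor is ample exactly when $a>11b>0$, and nef exactly when $a\ge11b\ge0$. So the conditions are necessary.

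If they hold, then $D=N_gA$, where $A=a'\lambda-b'\delta$ has integer coefficients with $a'>11b'>0$. The class $A-\kappa=(a'-12)\lambda-(b'-1)\delta$ is nef. Hence $D-N_g\kappa$ is nef.

By [R-S], $\sum_{p\le x}\log p>0.84x$ for $x\ge101$. For $g\ge51$ this gives
$$\log N_g>1.68g-2.64>\log(10^{10}g^{15}).$$
Now apply Theorem 5. ∎

*Remark.* The same reasoning applies outside this plane. An ample divisor $D=a\lambda-\sum b_i\delta_i$ which descends is very ample as soon as $D-\eta_g\,a\kappa$ is nef, where $\eta_g=10^{10}g^{15}/N_g=e^{-(2+o(1))g}$.

**Theorem 8.** *The least degree $d_g$ of a projective embedding of $\overline M_g$ satisfies $\log d_g=(6+o(1))g^2$.*

*Proof.* Blow up a point without automorphisms, with exceptional divisor $Z$. By Theorem 2 the class $c\kappa-Z$ is nef, so $\kappa^n\ge c^{-n}$. Conversely, the estimates for Weil–Petersson volumes [M-Z] give $\kappa^n\le g^{O(g)}$. Thus $|\log\kappa^n|=O(g\log g)$.

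For the lower bound, let $D=a\lambda-\sum b_i\delta_i$ be very ample. By [Fa, Theorem 1], we have $a-12b_0+b_1\ge0$ and $2b_0\ge b_i\ge0$. In particular $a\ge10b_0$.

On every complete curve not contained in the boundary, Moriwaki's inequality [Mo] reads
$$(8g+4)\lambda\ge g\delta_0+\sum_{i\ge1}4i(g-i)\delta_i.$$
For $g\ge4$ it implies $9\lambda\ge\delta_0+2\sum_{i\ge1}\delta_i$. On such curves we therefore have
$$D\ge(a-9b_0)\lambda\ge a\lambda/10\ge a\kappa/120.$$
Apply this to general complete intersections with classes proportional to $D^i\kappa^{n-1-i}$, for $0\le i<n$. With Proposition 6 we obtain
$$D^n\ge(a/120)^n\kappa^n\ge(N_g/120)^n\kappa^n.$$
Since $\log N_g\sim2g$, this is the lower bound.

For the upper bound, recall that $\operatorname{Aut}(X)$ acts faithfully on $\operatorname{Pic}^0(X)$ [D-M, Theorem 1.13]. It thus acts faithfully on a lattice of rank at most $2g$. So the order of every automorphism divides
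$$L_g=\operatorname{lcm}\{p^k:\varphi(p^k)\le2g\}.$$
Therefore $L_g\kappa$ descends, and it is very ample for $g\ge51$. Finally,
$$\log L_g=\sum_{p\le2g+1}\log p+O(\sqrt g\log g)\sim2g.\qquad∎$$

## 4. Generators and equations.

Let $A=a\lambda-b\delta$ be ample on the stack, so that $A-\kappa$ is nef. Write $\mathcal F(k)=\mathcal F\otimes\mathcal O(kA)$ and $R_k=H^0(\mathcal O(k))$.

We use a weighted form of Mumford's regularity argument (cf. [La, §1.8]). Call a vector bundle $\mathcal F$ *$r$-regular* if $H^i(\mathcal F(k))=0$ for all $i>0$ and $k\ge r$. By Kodaira vanishing, $\mathcal O$ is 3-regular.

Let $\gamma_g$ be the largest order of a torsion element of $GL_{2g}(\mathbb Z)$. By [L-N], $\log\gamma_g\sim\sqrt{2g\log g}$. Put
$$k_0=10^6g^{13},\qquad\sigma=2gk_0+\gamma_g,\qquad\tau=(n+1)\sigma+3.$$

At a point $x$, the automorphism group acts on the fibre of $A$ through a cyclic group. Its order $e_x$ is at most $\gamma_g$. If $k\ge k_0$ is a multiple of $e_x$, then Proposition 3 with $s=0$ gives an element of $R_k$ not vanishing at $x$. So there are finitely many sections $f_i\in R_{k_i}$, with $0<k_i\le\sigma$, without a common zero.

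The Koszul complex of the $f_i$ is exact, and coherent cohomology vanishes above degree $n$. Tensoring this complex with an $r$-regular bundle gives
$$H^0(\mathcal F(k))=\sum_i f_i\,H^0(\mathcal F(k-k_i))\qquad\text{for }k\ge r+(n+1)\sigma.\tag{2}$$

**Theorem 9.** *Let $a>11b>0$ be coprime, and let $\beta$ be the largest degree of a minimal generator of $\bigoplus_k H^0\big(\overline{\mathcal M}_g,k(a\lambda-b\delta)\big)$. Then, uniformly in $a$ and $b$,*
$$\log\beta=(1+o(1))\sqrt{2g\log g}.$$
*In particular this holds for $\kappa$ and for the log canonical class $13\lambda-\delta$.*

*Proof.* Formula (2) for $\mathcal F=\mathcal O$ gives $\beta<\tau$. This is the upper bound.

For the lower bound, choose the integer $y$ maximal with $\sum_{5\le p\le y}(p-1)/2\le g-1$. The prime number theorem gives $y\sim\sqrt{2g\log g}$.

Attach the curves $Y_p$, for $5\le p\le y$, to a smooth curve of the remaining genus. As $a$ and $b$ are coprime, we can attach each $Y_p$ at a point for which the exponent in (1) is nonzero. At the resulting point $x$, the order $e_x$ is divisible by $\prod_{5\le p\le y}p=e^{(1+o(1))y}$. Some generator does not vanish at $x$, and its degree is a multiple of $e_x$. ∎

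Recall that property $(N_p)$ of [Gr] means that the embedding is projectively normal and that the first $p$ steps of the resolution of its ideal are linear, beginning with quadrics.

**Theorem 10.** *For all sufficiently large $g$, every ample divisor $D=a\lambda-b\delta$ which descends embeds $\overline M_g$ as a projectively normal variety whose ideal is generated by quadrics. Moreover, $(N_p)$ holds for all $p\le e^g$.*

*Proof.* Write $D=NA$ with $N=N_g$, and use the notation above for this $A$.

Every $e_x$ divides the squarefree number $N$. Multiply $e_x$ by further prime factors of $N$ until the product is at least $k_0$. The result is at most $\sigma$. So we may choose the $f_i$ with all $k_i$ dividing $N$.

We first claim that
$$R_N\cdot R_k=R_{N+k}\qquad\text{for }k\ge r_0:=\tau+2\sigma^3.\tag{3}$$
By (2), the space $R_{N+k}$ is spanned by products $f_{i_1}\cdots f_{i_m}u$ with $\deg u<\tau$. The degrees $k_{i_j}$ have sum greater than $N+2\sigma^3$. It suffices to find a subsum equal to $N$.

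Some value $e$ occurs at least $\sigma$ times; set aside $\sigma$ copies of it. Group the remaining terms into packets of $e$ equal terms. The terms left over have sum at most $\sigma^3$, so the packets have total sum at least $N$. The sum of each packet is a multiple of $e$ and is at most $e\sigma$.

Take packets as long as their total does not exceed $N$. Since $e$ divides $N$, the deficit is a multiple of $e$ smaller than $e\sigma$. The copies set aside make it up. This proves (3).

Let $M$ be the kernel of the surjection $R_N\otimes\mathcal O\to\mathcal O(N)$. By (3), $M$ is $r_0$-regular.

Call a bundle *admissible* if, at every point, its fibre is a sum of powers of the character on the fibre of $A$. The bundle $M$ is admissible, since it descends. If $\mathcal F$ is admissible and $r$-regular, consider the map
$$\bigoplus_{r\le k<r+(n+1)\sigma}H^0(\mathcal F(k))\otimes\mathcal O(-k)\longrightarrow\mathcal F.$$
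By (2), it is surjective on sections in all degrees at least $r$. By admissibility and Serre vanishing, it is then surjective as a map of bundles. Its kernel is admissible and $(r+\tau)$-regular.

Iterating, we resolve $M$ by bundles $\mathcal L_0,\mathcal L_1,\dots$, where $\mathcal L_j$ is a sum of bundles $\mathcal O(-k)$ with $k\le r_0+(j+1)\tau$. Tensor this resolution with an $r$-regular bundle $\mathcal G$. Only the terms with $j<n$ can affect higher cohomology, so $M\otimes\mathcal G$ is $(r+r_0+n\tau)$-regular.

By induction, $M^{\otimes i}$ and its direct summand $\bigwedge^iM$ are $i(r_0+n\tau)$-regular. Therefore
$$H^1\Big(\bigwedge\nolimits^iM\otimes\mathcal O(jD)\Big)=0\qquad\text{for }j\ge1\text{ and }1\le i\le N/(r_0+n\tau).$$
This vanishing for $i\le p+1$ implies $(N_p)$ ([Gr]; [La, §1.8]). Since $N=e^{(2+o(1))g}$ and $r_0+n\tau=e^{o(g)}$, the theorem follows. ∎

**Question.** *Does Theorem 7 hold for all $g$? Is there an ample line bundle on some $\overline M_g$ which is not very ample?*
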